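\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\Venereau}{V\'en\'ereau }
\newcommand{\Vtype}{V\'en\'ereau-type }
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{\Vtype polynomials that are not coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the \Vtype polynomials $y+xQ(x,v,w)\in\IC[x,y,z,u]$, which Lewis proposed as counterexamples to the Abhyankar--Sathaye and Dolgachev--Weisfeiler conjectures. We show that such a polynomial is not a coordinate, even over $\IC$, whenever $Q(0,0,w)$ is nonconstant. We prove the same for the Daigle--Freudenburg polynomials $y+x^n(xz+y(yu+P(z)))$ with $\deg P>2n$. Each of these defines an $\IA^2$-fibration over $\IA^2$ that is nontrivial even over the completed local ring at the origin. Thus the Dolgachev--Weisfeiler conjecture fails in relative dimension two in characteristic zero. Every other \Vtype polynomial is reduced to the form $y+x^2\beta(w)$ for an explicit $\beta$, and is a coordinate if $\beta$ is constant. The case of nonconstant $\beta$, which includes the first \Venereau polynomial, remains open.
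\end{abstract}

\section{Introduction}

We write $R^{[n]}$ for a polynomial ring in $n$ variables over a commutative ring $R$. An element of $R^{[n]}$ is an {\em $R$-coordinate} if it belongs to a set of $n$ generators of this $R$-algebra. A coordinate cuts out an affine space, and it defines a fibration by affine spaces. Two classical conjectures assert that these properties can be reversed.

\begin{conjecture}[Abhyankar--Sathaye]\label{AS}
If $R$ is a $\IQ$-algebra, $f\in R^{[n]}$ and $R^{[n]}/(f)\cong R^{[n-1]}$, then $f$ is an $R$-coordinate.
\end{conjecture}

\begin{conjecture}[Dolgachev--Weisfeiler \cite{VD}]\label{DW}
Every $\IA^n$-fibration over a smooth complex variety is locally trivial in the Zariski topology.
\end{conjecture}

Conjecture \ref{DW} holds for $n=1$ \cite{KW}, and for $n=2$ over a curve \cite{Sathaye}. Both conjectures were recently disproved in preprints of OpenAI. These give a hyperplane and stable coordinate in $\IC^{[4]}$ that is not a coordinate \cite{OAI2}, and $\IA^3$-fibrations that are not locally trivial \cite{OAI1}. Asok, Dubouloz, Wendt and Wittich \cite{ADWW} extended the latter to large families. Nontrivial $\IA^2$-fibrations over discrete valuation rings not containing $\IQ$ go back to Asanuma \cite{Asanuma}. To our knowledge, however, the case $n=2$ of Conjecture \ref{DW} has remained open; see \cite{BP,Ghosh}.

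The standard test cases for $n=2$ lie in $\IC[x,y,z,u]$. Put
\begin{equation}\label{pvw2}
p=yu+z^2,\qquad v=xz+yp,\qquad w=x^2u-2xzp-yp^2 .
\end{equation}
\Venereau \cite{Vthesis} showed that $b_m=y+x^mv$ is a $\IC[x]$-coordinate for $m\geq3$, and Lewis \cite{Lewis} settled $m=2$. Lewis also introduced the {\em \Vtype polynomials} $f=y+xQ$ with $Q\in\IC[x,v,w]$. For each of them $(x,f)\colon\IA^4\to\IA^2$ is an $\IA^2$-fibration, and he proved that $f$ is a coordinate if $Q\in x^2\IC[x,v,w]+xv\IC[v^2,w]$. Daigle and Freudenburg \cite{DF} generalized $b_m$ in another direction, replacing $z^2$ by a polynomial $P(z)$. Their polynomials $y+x^n(xz+y(yu+P(z)))$ are coordinates when $n>\deg P$ or $n=\deg P=2$; see Blanc and Poloni \cite{BP}. We know of no earlier proof that any member of either family fails to be a coordinate.

We show that the Daigle--Freudenburg polynomials with $\deg P>2n$ are not coordinates, even over $\IC$ (Theorem \ref{DFthm}). The simplest is
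\[
y+x\bigl(xz+y(yu+z^3)\bigr).
\]
We then show that a \Vtype polynomial is not a coordinate whenever $Q(0,0,w)$ is nonconstant (Theorem \ref{Vthm}); the simplest is $y+xw$. In both cases the fibration is not locally trivial. So Conjecture \ref{DW} is false for $n=2$, and in fact it fails over every smooth affine variety of dimension at least two (Corollary \ref{base}). The same polynomials disprove Conjecture \ref{AS} for $R=\IC[x]$ and $n=3$.

When $Q(0,0,w)$ is constant we reduce $f$ to the normal form $y+x^2\beta(w)$ (Theorem \ref{normalform}). This gives a criterion for being a coordinate that extends Lewis's. We do not decide the polynomials with nonconstant $\beta$. In particular, {\em the question whether $b_1$ is a coordinate is not answered here}.

The negative results use the passage from a locally nilpotent derivation to a homogeneous one, as developed by Kaliman and Makar-Limanov \cite{KML}. The outline is the same as in \cite{OAI2}: one shows that no such derivation can kill the initial forms of both $f$ and an element of negative weight. Our filtration and the analysis of its graded ring are different.

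\section{Preliminaries}

\begin{definition}
Let $R$ be a noetherian ring.
\begin{enumerate}
\item A finitely generated flat $R$-algebra is an {\em $\IA^n$-fibration} if its fiber at each $\mathfrak p\in\Spec R$ is isomorphic to $\kappa(\mathfrak p)^{[n]}$.
\item $f\in R^{[n]}$ is a {\em hyperplane} if $R^{[n]}/(f)\cong R^{[n-1]}$, and a {\em $1$-stable coordinate} if it is an $R$-coordinate of $R^{[n+1]}$.
\item An affine domain over a field $k$ is {\em rigid} if it has no nonzero locally nilpotent $k$-derivation.
\end{enumerate}
\end{definition}

We need two published results. The second sentence of the first follows from its first sentence and \cite{BCW}.

\begin{theorem}[Sathaye \cite{Sathaye}]\label{sathaye}
An $\IA^2$-fibration over a discrete valuation ring containing $\IQ$ is a polynomial ring. Hence so is an $\IA^2$-fibration over $\IC[x]$.
\end{theorem}

\begin{theorem}[van den Essen, Maubach, \Venereau \cite{EMV}]\label{lifting}
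Let $R$ be a $\IQ$-algebra. Every $R[x]/(x^m)$-automorphism of $(R[x]/(x^m))^{[n]}$ with Jacobian determinant $1$ lifts to an $R[x]$-automorphism of $R[x]^{[n]}$.
\end{theorem}

We also use the following standard facts \cite[Chapter 1]{Freud}. Let $\delta\neq0$ be a locally nilpotent $k$-derivation of a domain $\Lambda$, where $k$ is a field of characteristic zero.
\begin{itemize}
\item The kernel is factorially closed: if $gh\in\ker\delta$ is nonzero, then $g,h\in\ker\delta$. Moreover $\delta$ remains locally nilpotent after inverting nonzero elements of $\ker\delta$.
\item Inverting all of these elements turns $\Lambda$ into a polynomial ring $K[r]$, where $K$ is the fraction field of $\ker\delta$, and $\Lambda\cap K=\ker\delta$. We call $K[r]$ the {\em generic orbit} of $\delta$.
\item Suppose $\Lambda=k^{[n]}/(G)$, and give the variables positive integer weights. If the highest weight part $G_0$ of $G$ is irreducible, then $\delta$ induces a nonzero homogeneous locally nilpotent derivation of $k^{[n]}/(G_0)$.
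\end{itemize}
The next lemma is a familiar consequence of the Mason--Stothers theorem.

\begin{lemma}\label{mason}
Let $K$ be a field of characteristic zero, $a_1,a_2\in K^*$ and $\xi,\eta,\zeta\in K[r]$.
\begin{enumerate}
\item If $\xi,\eta,\zeta$ are nonzero and pairwise coprime, $a_1\xi^l+a_2\eta^m=\zeta^n$ and $\frac1l+\frac1m+\frac1n\leq1$, then $\xi,\eta,\zeta\in K$.
\item If $a_1\xi^l+a_2\eta^m\in K^*$ with $l,m\geq2$, then $\xi,\eta\in K$.
\end{enumerate}
\end{lemma}

Both families come from one construction. From now on $B=\IC[x,y,z,u]$. Let $P\in\IC[z]$ have degree $d\geq2$ and leading coefficient $c$, and define
\begin{equation}\label{pvw}
p=yu+P(z),\qquad v=xz+yp,\qquad w=\frac{x^dp-x^dP(v/x)}{y}.
\end{equation}
Modulo $y$ we have $x^dP(v/x)\equiv x^dP(z)\equiv x^dp$, so $w\in B$. For $P=z^2$ we recover \eqref{pvw2}. Set
\[
A=\IC[x^{\pm1},y,v,w].
\]
This ring contains $p=P(v/x)+yw/x^d$ and $z=(v-yp)/x$. It also contains $u=(p-P(z))/y$, because $p\equiv P(v/x)\equiv P(z)$ modulo $yA$. Hence $A=B[x^{-1}]$, and $x,y,v,w$ are algebraically independent.

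The following properties are known for both families \cite{Lewis,Lewis2,BP}.

\begin{proposition}\label{known}
Let $f=y+xQ$ with $Q\in\IC[x,v,w]$. Then $B$ is an $\IA^2$-fibration over $\IC[x,f]$. Over $\IC[x]$, the polynomial $f$ is a $1$-stable coordinate, and $f-a$ is a hyperplane for every $a\in\IC$.
\end{proposition}

\begin{proof}
We have $B[x^{-1}]=\IC[x^{\pm1},f][v,w]$ and $B/xB=\IC[f][z,u]$. So all fibers are affine planes, and flatness follows because both rings are regular. Theorem \ref{sathaye} applies to $B/(f-a)$. Finally, $f$ is a coordinate over every residue field of $\IC[x]$, and such polynomials are $1$-stable coordinates by \cite{EO}.
\end{proof}

For such an $f$ we write $\widehat B_f=B\otimes_{\IC[x,f]}\IC[[x,f]]$. If the fibration is trivial on a Zariski or \'etale neighborhood of the origin, then $\widehat B_f$ is a polynomial ring over $\IC[[x,f]]$.

\section{The Daigle--Freudenburg polynomials}

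\begin{theorem}\label{DFthm}
Let $n\geq1$ and $\deg P>2n$, and put $f=y+x^n(xz+y(yu+P(z)))$. Then $f$ is not a $\IC$-coordinate of $B$, and $\widehat B_f$ is not a polynomial ring over $\IC[[x,f]]$.
\end{theorem}

\begin{corollary}\label{base}
Let $Y$ be a smooth affine complex variety. Every $\IA^2$-fibration over $Y$ is Zariski locally trivial if and only if $\dim Y\leq1$.
\end{corollary}

\begin{proof}
For $\dim Y\leq1$ this follows from Theorem \ref{sathaye}. Otherwise choose regular functions $a_1,\ldots,a_m$ that are local parameters at a closed point of $Y$, and pull back the fibration of Theorem \ref{DFthm} along $(a_1,a_2)\colon Y\to\IA^2$. If the pullback were trivial near the point, it would be trivial over $\IC[[a_1,\ldots,a_m]]$. It would then be trivial over the quotient $\IC[[a_1,a_2]]$, contrary to the theorem.
\end{proof}

\begin{remark}
By Proposition \ref{known}, $B^{[1]}\cong R^{[3]}$ over $R=\IC[x,f]$, whereas $B\not\cong R^{[2]}$ over $R$. So the affine plane is not cancellative over $\IC^{[2]}$.
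\end{remark}

To prove Theorem \ref{DFthm} we grade $A$. Choose positive integers $\lambda,\mu$ with
\begin{equation}\label{ineq}
(2d-1)\mu<d\lambda ,
\end{equation}
so that in particular $\mu<\lambda$, and set
\begin{equation}\label{weights}
\wt x=\lambda,\qquad \wt y=d\mu,\qquad \wt v=\mu,\qquad \wt w=0 .
\end{equation}
Both families are handled by the following criterion, which we prove at the end of the section.

\begin{theorem}\label{criterion}
Let $f=y+xQ$ with $Q\in\IC[x,v,w]$. Suppose that every monomial of $xQ$ has weight at least $d\mu$, and let $xQ_0$ be the sum of the terms of weight $d\mu$. Let $k=\IC(s,t)$ be a rational function field, and suppose that
\begin{equation}\label{Lambda}
\Lambda=k[x,v,w]\big/\bigl(sx^{d+1}-(t-xQ_0)w-cv^d\bigr)
\end{equation}
is rigid. Then $f$ is not a $\IC$-coordinate of $B$, and $\widehat B_f$ is not a polynomial ring over $\IC[[x,f]]$.
\end{theorem}

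\begin{proof}[Proof of Theorem \ref{DFthm}]
Take $\lambda=d-1$ and $\mu=n$. Since $2n\leq d-1$, inequality \eqref{ineq} holds. The monomial $x^nv$ has weight $dn$, so $xQ_0=x^nv$. Thus $\Lambda$ is defined by
\[
\ell w=g,\qquad\text{where}\quad \ell=t-x^nv,\quad g=sx^{d+1}-cv^d .
\]
Suppose that $\Lambda$ has a nonzero locally nilpotent $k$-derivation, with generic orbit $K[r]$. The field $K$ has transcendence degree one over $k$. Choose a nonzero $k$-derivation $\partial$ of $K$, extend it by $\partial r=0$, and define on $K[r]$
\[
J(h_1,h_2)=\partial h_1\cdot\frac{dh_2}{dr}-\frac{dh_1}{dr}\cdot\partial h_2 .
\]
The derivations $\partial$ and $d/dr$ are linearly independent, and $x,v$ is a transcendence basis of $K(r)$ over $k$. Hence $J(x,v)\neq0$. With degrees taken in $r$, we get
\begin{equation}\label{degJ}
0\leq\deg J(x,v)<\deg x+\deg v .
\end{equation}
By the chain rule,
\[
\ell\,J(\ell,w)=J(\ell,g)=\bigl(ncd\,x^{n-1}v^d+(d+1)s\,x^{n+d}\bigr)J(x,v).
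\]
Modulo $\ell$ we have $cv^d\equiv sx^{d+1}$, so the factor in parentheses is congruent to $(nd+d+1)s\,x^{n+d}$. This is a unit modulo $\ell$, since $x^nv\equiv t$. Therefore $\ell$ divides $J(x,v)$ in $K[r]$. But $\deg x+\deg v>0$ by \eqref{degJ}, so $\deg\ell=n\deg x+\deg v>\deg J(x,v)$, a contradiction. Hence $\Lambda$ is rigid, and Theorem \ref{criterion} applies.
\end{proof}

It remains to prove Theorem \ref{criterion}, whose hypotheses we assume for the rest of the section. The grading extends to $A[y^{-1}]$. For nonzero $h$ in this ring, let $\bar h$ be its nonzero homogeneous component of least weight, and let $\ord h$ be that weight. We call $\bar h$ the {\em initial form} of $h$; it is multiplicative in $h$. Note that $\bar f=y+xQ_0$.

Let $S\subset A$ be the $\IC$-algebra spanned by the initial forms of the nonzero elements of $B$. It contains $x,y,v,w$. Define
\[
\theta=\frac{yw+cv^d}{x^{d+1}},\qquad T=\IC[x,y,v,w,\theta]\subset A .
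\]
The relation $x^dp=yw+x^dP(v/x)$ and the inequality $\mu<\lambda$ give
\begin{equation}\label{pbar}
\bar p=x\theta,\qquad \ord p=d(\mu-\lambda)<0 .
\end{equation}
Inequality \eqref{ineq} says precisely that $\ord(yp)<\ord v$. Since $xz=v-yp$, it follows that
\begin{equation}\label{zbar}
\bar z=-y\theta .
\end{equation}

\begin{lemma}\label{graded}
We have $S\subset T$ and $S[\bar f^{-1}]=T[\bar f^{-1}]$. Every homogeneous element of $S$ of negative weight lies in $\theta T$.
\end{lemma}

\begin{proof}
Since $u=(p-P(z))/y$, we have $B\subset\IC[x,y^{\pm1},z,p]$. By the relation $xz=v-yp$, the latter ring is spanned over $\IC$ by the elements
\[
x^iv^jp^ly^m\quad(i\geq0)\qquad\text{and}\qquad z^iv^jp^ly^m\quad(i\geq1),
\]
with $j,l\geq0$ and $m\in\IZ$. By \eqref{pbar} and \eqref{zbar}, their initial forms are
\[
x^{i+l}\theta^lv^jy^m\qquad\text{and}\qquad(-1)^ix^l\theta^{i+l}v^jy^{i+m}.
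\]
Up to sign, these are pairwise distinct Laurent monomials in the algebraically independent elements $x,\theta,v,y$. So they cannot cancel in a linear combination. Consequently, for every nonzero $h\in B$,
\[
\bar h\in\IC[x,y^{\pm1},v,\theta]\subset T[y^{-1}].
\]
We also have $\bar h\in A=T[x^{-1}]$. The only relation among the five generators of $T$ is the irreducible one, $x^{d+1}\theta=yw+cv^d$. Hence $T/xT\cong\IC[y,v,w,\theta]/(yw+cv^d)$ is a domain in which $y\neq0$. It follows that $T[x^{-1}]\cap T[y^{-1}]=T$, and so $S\subset T$.

Next, $\bar f\theta=y\theta+x\theta Q_0=-\bar z+\bar pQ_0\in S$, which gives $S[\bar f^{-1}]=T[\bar f^{-1}]$. The last assertion holds because $x,y,v,w$ all have nonnegative weight.
\end{proof}

\begin{lemma}\label{noLND}
Let $\delta\neq0$ be a $\IC$-derivation of $A$ that restricts to a locally nilpotent derivation of $S$ and satisfies $\delta\bar f=0$. Then $\delta$ kills no nonzero homogeneous element of $S$ of negative weight.
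\end{lemma}

\begin{proof}
Suppose that it kills such an element $h$. Since $\delta\bar f=0$, the derivation $\delta$ is locally nilpotent on $S[\bar f^{-1}]=T[\bar f^{-1}]$. It is nonzero there, because this ring has the same fraction field as $A$. By Lemma \ref{graded} we have $h\in\theta T$, so $\delta\theta=0$ by factorial closure.

Put $t=\bar f$ and $s=\theta$. Then $y=t-xQ_0$, and
\[
T=\IC[s,t,x,v,w]\big/\bigl(sx^{d+1}-(t-xQ_0)w-cv^d\bigr).
\]
Inverting the nonzero elements of $\IC[s,t]$, we obtain a nonzero locally nilpotent $k$-derivation of $\Lambda$. This contradicts the rigidity of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $B=\IC[f,F_1,F_2,F_3]$. Since $\ord f>0$ and $\ord p<0$, some $F_i$ has negative order, say $F_1$. The derivation $D=\partial/\partial F_2$ is locally nilpotent on $B$ and kills $f$ and $F_1$. Its extension to the finitely generated graded ring $A$ is a finite sum of homogeneous derivations. Let $\delta$ be the nonzero summand of least degree. Comparing lowest components, we find for each nonzero $h\in B$ that
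\begin{equation}\label{lowest}
\delta\bar h=0,\qquad\text{or else}\qquad Dh\neq0\ \text{ and }\ \delta\bar h=\overline{Dh}.
\end{equation}
Hence $\delta$ preserves $S$, is locally nilpotent on $S$, and kills $\bar f$ and $\bar F_1$. This contradicts Lemma \ref{noLND}.

Now put $\widehat R=\IC[[x,f]]$. By flatness, $\widehat B_f$ embeds in $\widehat B_f[x^{-1}]=\widehat R[x^{-1}][v,w]$. A nonzero element $h$ of this ring is a series in monomials $x^if^jv^lw^m$, with $i$ bounded below and $l,m$ bounded. Give $f$ the weight $d\mu$, and define $\ord h$ and $\bar h\in A$ by keeping the finitely many terms of least weight and replacing $f$ by $\bar f$. The elements $x,\bar f,v,w$ are homogeneous and algebraically independent, and $A=\IC[x^{\pm1},\bar f,v,w]$. So this extends the previous definitions, and initial forms are still multiplicative. By truncating coefficients in $\widehat R$, any element of $\widehat B_f$ can be written as an element of $B$ plus an element of arbitrarily large order. Therefore the initial forms of the nonzero elements of $\widehat B_f$ lie in $S$.

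If $\widehat B_f$ is a polynomial ring over $\widehat R$, then $\widehat B_f=\widehat R[F_1,F_2]$. Elements of $\widehat R$ have nonnegative order, so as before we may assume $\ord F_1<0$. On $\widehat R[x^{-1}][v,w]$ write
\[
D=\frac{\partial}{\partial F_2}=g_1\frac{\partial}{\partial v}+g_2\frac{\partial}{\partial w},
\]
and let $e=\min(\ord g_1-\mu,\ \ord g_2)$, where $\ord0=\infty$. Define a $\IC[x^{\pm1},\bar f]$-derivation $\delta\neq0$ of $A$ as follows. Put $\delta v=\bar g_1$ if $\ord g_1=e+\mu$, put $\delta w=\bar g_2$ if $\ord g_2=e$, and let these values be zero otherwise. Then \eqref{lowest} holds for all nonzero $h\in\widehat B_f$, and Lemma \ref{noLND} is contradicted again.
\end{proof}

\section{\Vtype polynomials}

In this section $P=z^2$, so $p,v,w$ are given by \eqref{pvw2} and $yw+v^2=x^2p$. We attach two polynomials in $w$ to each \Vtype polynomial.

\begin{definition}
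For $f=y+xQ$ with $Q=Q(x,v,w)$, set
\[
\alpha(w)=Q(0,0,w),\qquad
\beta(w)=\frac{\partial Q}{\partial x}(0,0,w)+\frac w4\left(\frac{\partial Q}{\partial v}(0,0,w)\right)^2 .
\]
\end{definition}

\begin{theorem}\label{Vthm}
If $\alpha$ is nonconstant, then $f$ is not a $\IC$-coordinate of $B$, and $\widehat B_f$ is not a polynomial ring over $\IC[[x,f]]$.
\end{theorem}

\begin{proof}
Take $\lambda=2$ and $\mu=1$, which satisfy \eqref{ineq}. Every monomial of $xQ$ has weight at least $2$, and $Q_0=\alpha(w)$. By Theorem \ref{criterion}, it suffices to show that
\[
\Lambda=k[x,v,w]\big/\bigl(v^2-sx^3-xw\alpha(w)+tw\bigr)
\]
is rigid. Suppose not. Let $aw^e$ be the leading term of $w\alpha(w)$, so that $e\geq2$, and give $x,v,w$ the new weights $2e,3e,4$. Passing to highest weight parts and replacing $k$ by its algebraic closure, we obtain a nonzero homogeneous locally nilpotent derivation $\delta$ of the domain
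\[
\Lambda_0=k[x,v,w]\big/\bigl(v^2-x(sx^2+aw^e)\bigr).
\]
Let $K[r]$ be its generic orbit. We show that $x,w\in K$. This forces $v\in K$ and $\delta=0$, which is the desired contradiction.

The only prime of $\Lambda_0$ containing $x$ and $w$ is $(x,v,w)$, which has height two. Since $K[r]$ is a one-dimensional localization of $\Lambda_0$, the elements $x$ and $w$ are coprime in $K[r]$. So are $x$ and $sx^2+aw^e$, whose product is a square. Thus, over an algebraic closure $K'$ of $K$,
\begin{equation}\label{squares}
x=\xi^2,\qquad s\xi^4+aw^e=\eta^2,
\end{equation}
with $\xi,w,\eta\in K'[r]$ nonzero and pairwise coprime. If $e\geq4$, we are done by Lemma \ref{mason}(1). If one of $x,w$ lies in $K$, we are done by Lemma \ref{mason}(2).

So let $e\in\{2,3\}$, and suppose that neither $x$ nor $w$ lies in $K$. The kernel of $\delta$ is graded and has transcendence degree one, so it contains a nonzero homogeneous element $h$ of positive weight. For these values of $e$, the weight of $v$ is not an integer combination of the weights of $x$ and $w$. Hence $h$ lies in $k[x,w]$ or in $vk[x,w]$, and $h^2$ is a homogeneous element of $k[x,w]$. We factor $h^2$ and use factorial closure. For some $\kappa\in k^*$, the kernel contains $x^2-\kappa w^3$ if $e=3$, and $x-\kappa w$ if $e=2$.

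If $e=3$, then $\xi^4-\kappa w^3\in K^*$, and Lemma \ref{mason}(2) gives $x,w\in K$.

If $e=2$, write $sx^2+aw^2=\ell_1\ell_2$, where $x,\ell_1,\ell_2$ are pairwise nonproportional linear forms in $x,w$. These forms are pairwise coprime in $K'[r]$, so all three are squares by \eqref{squares}. We may assume that $\ell_1$ is not proportional to $x-\kappa w$. Then $x-\kappa w=a_1x+a_2\ell_1\in K^*$ with $a_1,a_2\in k^*$. Lemma \ref{mason}(2) gives $x,\ell_1\in K$, and hence $w\in K$.
\end{proof}

\begin{corollary}
The \Venereau complement
\[
c_1=y+xw=y+x^3u-2x^2z(yu+z^2)-xy(yu+z^2)^2
\]
is a hyperplane and a $1$-stable coordinate over $\IC[x]$, but it is not a coordinate over $\IC[x]$ or over $\IC$.
\end{corollary}

We turn to the polynomials for which $\alpha$ is constant. Subtracting $\alpha x$ from $f$ changes neither $\beta$ nor the property of being a $\IC[x]$-coordinate.

\begin{theorem}\label{normalform}
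If $\alpha$ is constant, then some $\IC[x]$-automorphism of $B$ sends $f-\alpha x$ to $y+x^2\beta(w)$. In particular, if $\alpha$ and $\beta$ are both constant, then $f$ is a $\IC[x]$-coordinate.
\end{theorem}

The proof uses the following variant of a criterion of Lewis \cite{Lewis}. Let $M=\IC[x,y,v,w]\subset B$, so that $M[x^{-1}]=B[x^{-1}]$.

\begin{lemma}\label{extend}
Let $\phi$ be a $\IC[x]$-automorphism of $M$ that is the identity modulo $xM$. Suppose that $\phi(x^2p)\equiv\varepsilon x^2p\pmod{x^3M}$ for some $\varepsilon\in1+xM$. Then $\phi$ extends to an automorphism of $B$.
\end{lemma}

\begin{proof}
Extend $\phi$ to $B[x^{-1}]$. By hypothesis, $\phi(y),\phi(v),\phi(p)$ lie in $B$ and are congruent to $y,v,p$ modulo $xB$. Hence $\phi(z)=(\phi(v)-\phi(y)\phi(p))/x\in B$. Next, $\phi(y)\phi(u)=\phi(p)-\phi(z)^2\in B$. Since $\phi(u)\in B[x^{-1}]$ and $x$ does not divide $\phi(y)$, we get $\phi(u)\in B$. Thus $\phi(B)\subset B$. As $\varepsilon$ is invertible modulo $x^3M$, the automorphism $\phi^{-1}$ satisfies the same hypotheses, so $\phi(B)=B$.
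\end{proof}

\begin{proof}[Proof of Theorem \ref{normalform}]
We may assume $\alpha=0$. We work in a polynomial ring $N=\IC[x,t,v,w]$. Put $q=tw+v^2$, and let $I$ be the ideal $(t,v)$ of $\IC[t,v,w]$. For $H\in\IC[t,v,w]$ define
\[
D_H=\frac{\partial H}{\partial v}\frac{\partial}{\partial w}-\frac{\partial H}{\partial w}\frac{\partial}{\partial v}.
\]
This derivation has divergence zero. So for $i\geq1$, the map $\exp(x^iD_H)$ is an automorphism of $N/x^3N$ with Jacobian determinant $1$, and it lifts to a $\IC[x,t]$-automorphism of $N$ by Theorem \ref{lifting}.

\begin{claim}\label{hamiltonian}
For each $g\in I$ there is an $H$ with $D_Hq\equiv g\pmod q$. If $g\in(t,v^2)$, then $H$ can be chosen in $I$, and in that case $D_H(I)\subset I$.
\end{claim}

\begin{proof}
Modulo $q$, the ideal $I$ is spanned by the monomials $t^ivw^j$ and $t^{i+1}w^j$ with $i,j\geq0$. The ideal $(t,v^2)$ is spanned by those among them that are divisible by $t$. The choice $H=t^iw^{j+1}$ gives $D_Hq=-2(j+1)t^ivw^j$. The choice $H=t^ivw^j$ gives $D_Hq\equiv(2j+1)t^{i+1}w^j\pmod q$. This proves the assertions about the existence of $H$. If $H\in I$, then $D_Ht=0$ and $D_Hv=-\partial H/\partial w\in I$.
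\end{proof}

Write $Q\equiv vQ_1(w)+v^2Q_2(v,w)+xQ_3(w)$ modulo $(xv,x^2)$, so that $\beta=Q_3+\frac14wQ_1^2$. We transform $q-xwQ$ in three steps, with all congruences taken modulo $x^3N$.

First let $\sigma_1$ send $v$ to $v+\frac12xwQ_1(w)$ and fix $x,t,w$. This completes the square in $v^2-xvwQ_1$. With $g=v^2wQ_2$, we obtain
\[
\sigma_1(q-xwQ)\equiv q-xg-x^2w\beta+x^2g'\qquad\text{for some }g'\in I .
\]
Second, use Claim \ref{hamiltonian} to write $D_Hq=g+E_1q$ with $H\in I$, and let $\sigma_2$ lift $\exp(xD_H)$. Since $q,g\in I$ and $D_H$ preserves $I$,
\[
\sigma_2\sigma_1(q-xwQ)\equiv(1+xE_1)q-x^2w\beta+x^2g'',
\]
where $g''=g'+\frac12D_H^2q-D_Hg\in I$. Third, write $D_{H'}q=-g''+E_2q$, and let $\sigma_3$ lift $\exp(x^2D_{H'})$. Then $\sigma=\sigma_3\sigma_2\sigma_1$ fixes $x$ and $t$, is the identity modulo $x$, and satisfies
\begin{equation}\label{sigma}
\sigma(q-xwQ)\equiv(1+xE_1+x^2E_2)(q-x^2w\beta).
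\end{equation}

Let $\iota_1,\iota_2\colon N\to M$ be the $\IC[x,v,w]$-isomorphisms given by $\iota_1(t)=f$ and $\iota_2(t)=y+x^2\beta(w)$. They agree modulo $x$, and
\[
\iota_1(q-xwQ)=yw+v^2=\iota_2(q-x^2w\beta).
\]
Since $yw+v^2=x^2p$, the congruence \eqref{sigma} shows that $\phi=\iota_2\sigma\iota_1^{-1}$ satisfies the hypotheses of Lemma \ref{extend}. So $\phi$ extends to $B$, and $\phi(f)=y+x^2\beta(w)$.
\end{proof}

\begin{remark}
Lewis's coordinates, with $Q\in x^2\IC[x,v,w]+xv\IC[v^2,w]$, all have $\alpha=\beta=0$; they include $b_2$. Theorem \ref{normalform} also covers, for instance, every $y+xv^2Q'$ with $Q'\in\IC[x,v,w]$. For $b_1$ we have $\beta=w/4$, which recovers Lewis's reduction of $b_1$ to $y+\frac14x^2w$.
\end{remark}

Theorems \ref{Vthm} and \ref{normalform} decide every \Vtype polynomial except those that reduce to $y+x^2\beta(w)$ with $\beta$ nonconstant. For these the method of Section 3 breaks down. Consider $f=y+x^2w$, and take weights with $\wt x=1$ for which both $f$ and $yw+v^2$ are homogeneous. The inequality $\ord(yp)<\ord v$, on which Lemma \ref{graded} rests, then forces $\wt w<-\frac12$. But for large $m$, the derivation $x^m\,\partial/\partial v$ of $\IC[x^{\pm1},f,v,w]$ preserves $B$, is locally nilpotent, and kills $f$ and $w$. So the analogue of Lemma \ref{noLND} is false. We nevertheless expect the sufficient condition in Theorem \ref{normalform} to be necessary.

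\begin{conjecture}
A \Vtype polynomial is a $\IC[x]$-coordinate only if $\alpha$ and $\beta$ are both constant. In particular, $b_1$ is not a $\IC[x]$-coordinate.
\end{conjecture}

\end{document}
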